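# Random-Field Interfaces with a Defect Plane: Pinning in the Marginal Dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the ground state of a two-dimensional elastic interface in a three-dimensional random-field medium containing a flat attractive defect. The interface has roughness exponent $2/3$. At this value the reward for staying near the defect and the cost of doing so have the same order at every width, so scaling does not decide whether a weak defect is felt.

We prove that it is. Every compactly supported defect potential with positive integral, however weak, strictly lowers the ground state energy per site and holds a positive fraction of the interface. In particular there is no depinning transition at positive strength. The proof locates, inside the disorder and on many length scales, stacks of potential wells which are exactly at their own pinning threshold.

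## 1 Introduction

An interface in a disordered medium wanders in order to collect favourable disorder, while a flat defect rewards it for staying in place. A strong defect wins this competition. Does a weak defect also win, or does the disorder detach the interface below some positive strength? For a path in a planar medium this question is the slow bond problem. Here we answer it for the standard elastic model of a domain wall in a three-dimensional random-field magnet.

**The random-field interface.** Let $(B_y)_{y\in\mathbb Z^2}$ be independent two-sided standard Brownian motions with $B_y(0)=0$. For a finite $\Lambda\subset\mathbb Z^2$ with outer vertex boundary $\partial\Lambda$, a *surface* is a function $\chi:\Lambda\cup\partial\Lambda\to\mathbb R$. Its energy is
$$H_\Lambda(\chi)=\frac12\sum_{\{y,z\}}(\chi_y-\chi_z)^2+\sum_{y\in\Lambda}B_y(\chi_y),$$
where the first sum runs over nearest-neighbour edges meeting $\Lambda$. The term $B_y(\chi_y)$ is the total random field in the column at $y$ between heights $0$ and $\chi_y$.

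**The defect plane.** Let $V:\mathbb R\to\mathbb R$ be bounded, upper semicontinuous and compactly supported. With $\Lambda_N=\{1,\dots,N-1\}^2$, put
$$\mathsf{GE}_N(V)=\min\Big\{H_{\Lambda_N}(\chi)-\sum_{y\in\Lambda_N}V(\chi_y):\ \chi=0\text{ on }\partial\Lambda_N\Big\},\qquad e(V)=\lim_{N\to\infty}\frac{\mathbb E\,\mathsf{GE}_N(V)}{N^2}.$$
The limit exists by subadditivity, since surfaces on smaller boxes can be joined along their zero boundary values. We check in §6.1 that it is finite.

**Theorem 1.** *If $\int V>0$, then $e(V)<e(0)$.*

The theorem applies to $V=\lambda\mathbf 1_{[-1,1]}$ for every $\lambda>0$. It also covers every disorder strength, because a constant in front of the Brownian motions can be removed by rescaling heights. Its geometric consequence is the following.

**Theorem 2.** *If $\int V>0$ and $\chi^N$ attains $\mathsf{GE}_N(V)$, then*
$$\liminf_{N\to\infty}N^{-2}\,\mathbb E\,\#\{y\in\Lambda_N:\chi^N_y\in\operatorname{supp}V\}>0.$$

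### 1.1 Background

The model goes back to Grinstein and Ma [GM] and Villain [Vi], who predicted the roughness exponent $\xi=2/3$. Dembin, Elboim and Peled [DEP] proved this prediction, following the study of short-range disorder in [DEHP].

By the scaling argument of Lipowsky and Fisher [LF], confining an interface to a slab of width $w$ costs about $w^{2-2/\xi}$ per site. A defect of strength $\lambda$ inside the slab returns about $\lambda/w$. A weak defect should therefore pin when $\xi<2/3$ and fail to pin when $\xi>2/3$. At $\xi=2/3$ the comparison is between $\lambda/w$ and $C/w$, which taken at face value suggests a positive threshold.

The same tie occurs for directed polymers in $1+1$ dimensions. There Kardar's simulations [Ka] indicated a positive threshold, while the later work of Tang and Lyuksyutov [TL], Balents and Kardar [BK], and Hwa and Nattermann [HN] argued against one. Basu, Sidoravicius and Sly [BSS] proved that the threshold is zero in Poissonian and exponential last passage percolation. Their proof concerns paths and uses estimates from exactly solvable models.

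For surfaces, the answer depends on the disorder. The two-dimensional Gaussian free field without disorder is pinned by an arbitrarily weak attraction (see [BV]). If a linear function with random slope takes the place of $B_y$, then even strong $\delta$-pinning fails to localize the field [KO]. To our knowledge, the marginal random-field case has remained open.

### 1.2 The $2/3$ Roughness Exponent and Gaussian Estimates

Write $Q_r(x)=x+([-r,r]^2\cap\mathbb Z^2)$. We quote one result about the model, the case $d=2$, $n=1$, $H=1/2$ of [DEP, Theorem 1.2].

**Theorem 1.1.** *Let $\theta$ minimize $H_{Q_\ell(0)}$ with zero boundary values. There are absolute constants $C,c>0$ such that $\mathbb P(\max|\theta|\ge t\ell^{2/3})\le Ce^{-ct^3}$ for all $t>0$ and all integers $\ell\ge1$.*

We also use three standard Gaussian facts. Consider $\sum_yB_y(\chi_y)$ plus a deterministic continuous function of $\chi$.

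* It has almost surely at most one minimizer [KP, Lemma 2.6].
* Let $X$ be its minimum over a compact set $\mathcal K$, minus $\sum_yB_y(\zeta_y)$ for a fixed $\zeta$. Then $\mathbb P(\pm(X-\mathbb EX)\ge t)\le e^{-t^2/2v}$, where $v=\max_{\chi\in\mathcal K}\|\chi-\zeta\|_1$. This is the Borell–TIS inequality [Bo].
* The difference of two such minima, attained at $\chi$ and $\theta$, has variance at most $\mathbb E\|\chi-\theta\|_1$. This is the Gaussian Poincaré inequality [Bo], since $\|\chi-\theta\|_1$ is the squared Cameron–Martin norm of the gradient of the difference.

### 1.3 Outline of the proof

We confine the surface to heights of order $L^{2/3}$, at a cost of $CL^{-2/3}$ per site. The height of the defect plane does not affect $e(V)$, so we place it at a uniformly random height $u$ in this range. It is then enough to modify the confined surface so that the gain per site, integrated over $u$, exceeds a large constant $M$. Averaging over translates of the defect, and using many length scales to overcome a loss of marginal order, are devices of [BSS].

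To produce the gain, consider a well of width $s$ and depth $a/s$, spread over a square much larger than $s^{3/2}$. By compactness there is a critical depth $a_c$. A well of this depth has a negligible effect on the energy, but a slightly deeper one captures a positive fraction of the square. We do not need to know whether $a_c$ is positive. A defect at a random height inside the well acts as an extra depth of order $1/s$, so it yields an integrated gain $\gamma>0$ per site. A stack of $n$ critical wells at different heights yields $n\gamma$, which exceeds $M$ when $n$ is large.

A stack is a Cameron–Martin direction whose norm does not depend on the scale. The disorder therefore contains one with a probability $p$ which is very small, but the same on every scale. We show that the surface does not avoid these stacks, by resampling the disorder locally as in [vdBK]. With about $1/p$ scales, the stacks it meets cover a fraction of the plane that does not depend on $n$.

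**Organisation of the paper.** Section 2 fixes notation and parameters, and §3 defines the key events. In §4 we show that a stack produces a large gain. In §5 we combine scales and locations and prove Theorems 1 and 2. Three estimates are used there and proved afterwards: the regularity of the confined surface in §6, the existence of critical wells in §7, and the probability bound for the key events in §8.

## 2 Notation and Preliminaries

Constants $C,c$ are absolute unless a subscript shows a dependence. We write $\|\cdot\|$ for the Euclidean norm.

### 2.1 Shifts, gluing and Gaussian coordinates

For deterministic $\psi$, the processes $B_y(\cdot+\psi_y)-B_y(\psi_y)$ have the same joint law as the $B_y$. We call this *shift invariance*; it also underlies [DEHP, DEP]. It has two consequences:

* Replacing $B_y(\chi_y)$ by $B_y(\chi_y+\psi_y)$ does not change the expectation of a minimum.
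* If $A$ is positive definite, the minimizer of $\frac12\langle\chi,A\chi\rangle+\sum B_y(\chi_y)-\langle f,\chi\rangle$ has the law of $A^{-1}f$ plus the minimizer for $f=0$.

An *energy* on $\Lambda$ is $H_\Lambda$ plus a sum of single-site terms. Every energy $H$ satisfies
$$H(\chi\vee\theta)+H(\chi\wedge\theta)\le H(\chi)+H(\theta),\tag{2.1}$$
as one checks edge by edge. The *excess* $\operatorname{exc}_H(\theta)$ is $H(\theta)$ minus the minimum of $H$ over surfaces with the boundary values of $\theta$. A *minimizer* is a surface with zero excess.

**Lemma 2.1.** *Suppose $\chi\le\theta$ on $\partial\Lambda$.*

*(a) For every energy $H$ we have $H(\chi\wedge\theta)\le H(\chi)+\operatorname{exc}_H(\theta)$.*

*(b) Let $\chi$ minimize $H_1$, and let $\theta$ be the unique minimizer of $H_2$ for its boundary values. If for each $y$ the term of $H_1-H_2$ at $y$ is nondecreasing on $[\theta_y,\infty)$, then $\chi\le\theta$ on $\Lambda$.*

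*The statements obtained by reflecting all heights also hold.*

*Proof.* The surface $\chi\vee\theta$ has the boundary values of $\theta$, so (a) follows from (2.1). For (b), we have $H_2(\chi)-H_2(\chi\wedge\theta)\le H_1(\chi)-H_1(\chi\wedge\theta)\le0$. Then (2.1) gives $H_2(\chi\vee\theta)\le H_2(\theta)$, so $\chi\vee\theta=\theta$. ∎

Let $F(\chi)=\sum_yF_y(\chi_y)$ be a finite sum of compactly supported, continuous, piecewise linear terms. Set
$$\|F\|_*^2=\sum_y\int(F_y')^2,\qquad Z_F=-\|F\|_*^{-1}\sum_y\int F_y'\,dB_y .$$
The *coordinate* $Z_F$ is a standard Gaussian, independent of $B_y^\perp=B_y+Z_F(F_y-F_y(0))/\|F\|_*$. Increasing $Z_F$ by $z$, with $B^\perp$ fixed, adds
$$-zF(\chi)/\|F\|_*\tag{2.2}$$
to the energy, up to a constant that does not depend on $\chi$.

### 2.2 The confined surface

Let $q_y=L^{-2}$ if $\lfloor y_1/L\rfloor$ is odd, and $q_y=0$ otherwise. The *confined surface* $\phi$ minimizes
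$$H^q(\chi)=H_{\Lambda_N}(\chi)+\tfrac12\sum_yq_y\chi_y^2$$
with zero boundary values. We extend it by zero to $\mathbb Z^2$.

Let $\Lambda^*$ be the set of $x$ such that $Q_{L/4}(x)\subset\Lambda_N$ and $q=0$ on $Q_{L/4}(x)$. We always take $N$ so large that $|\Lambda^*|\ge N^2/5$. The symbols $\mathbf P$ and $\mathbf E$ include an average over an independent uniform $x\in\Lambda^*$.

A *scale* is a number $\ell\in\{8,8^2,\dots\}$. We write $w=\ell^{2/3}$, so that $\ell^2=w^3$. Given $x$ and $\ell$, put $Q=Q_\ell(x)$. Its *core* $Q'=x+((-\ell/2,\ell/2]^2\cap\mathbb Z^2)$ has $\ell^2$ sites.

**Proposition 2.2.** *We have*
$$\mathbb E\,H_{\Lambda_N}(\phi)\le\mathbb E\,\mathsf{GE}_N(0)+CN^2L^{-2/3}.\tag{2.3}$$
*Moreover, for all $y,z\in\mathbb Z^2$ and every scale $\ell$,*
$$\mathbf E\phi_x^2\le CL^{4/3},\qquad \mathbf E(\phi_{x+y}-\phi_{x+z})^2\le C|y-z|^{4/3},\qquad \mathbf E\max_{\partial Q}|\phi-\phi_x|\le Cw.\tag{2.4}$$

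We shall push surfaces with the force $f=aw^{-2}\mathbf 1_Q$, where $a\in\mathbb R$. Let $\phi^{\ell,a}$ minimize $H^q-\langle f,\cdot\rangle$ on $\Lambda_N$ with zero boundary values. Let $\theta^{b,a}$ minimize $H_Q-\langle f,\cdot\rangle$ with the constant boundary value $b$, and write $\theta^b=\theta^{b,0}$. The notation $\min_b$ means a minimum over surfaces on $Q$ with boundary value $b$.

### 2.3 Wells

Let $R$ be a power of two and put $s=w/R$. The *well* at height $t$ is
$$T_t(\chi)=\frac1s\sum_{y\in Q'}\Big(1-\frac{|\chi_y-t|}{s}\Big)_+ .$$
It satisfies $0\le T_t\le\ell^2/s=Rw^2$ and $\|T_t\|_*^2=2\ell^2/s^3=2R^3$. For $a\ge0$, its effect on the energy is
$$G(a,t,b)=\min\nolimits_bH_Q-\min\nolimits_b(H_Q-aT_t).$$

**Proposition 2.3.** *There are an infinite set $\mathcal L$ of scales, an infinite set $\mathcal R$ of powers of two, a number $a_c\ge0$ and a function $g:[0,\infty)\to[0,\infty)$ with the following properties. We have $g(a_c)=0$ and $g(a)>0$ for $a>a_c$. For all $a\ge0$ and $K,\varepsilon>0$,*
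$$\lim_{\mathcal R\ni R\to\infty}\ \limsup_{\mathcal L\ni\ell\to\infty}\ \sup_{|b-t|\le Kw}\mathbb P\big(|G(a,t,b)-g(a)Rw^2|>\varepsilon Rw^2\big)=0.$$

### 2.4 Choice of Parameters

The parameters are fixed in the following order. The meaning of "large" is made precise in §4, §5 and §8.

1. $K_0$ and $C_0$ are large absolute constants.
2. $\delta=\frac17\int V$, $\ \gamma=g(a_c+\delta)>0$, and $\eta=\min(1,\gamma/20)$.
3. $M$ is large depending on $V$. Then $n$ is large, with $n+1$ a power of two.
4. A power of two $D\ge4$, a force $a_1$, and $K\ge(n+1)D$ are large, in this order.
5. $R\in\mathcal R$ is large. Put
$$\sigma=\sqrt{2nR^3},\qquad I=[a_c\sigma+R,\ a_c\sigma+R+1].$$
Let $p>0$ be the standard Gaussian measure of $I$, and let $m=\lfloor1/(6p)\rfloor$. We require $(2R+1)/\sigma\le\eta$ and $p\le1/12$.
6. The scales $\ell_1<\dots<\ell_m$ in $\mathcal L$ are large and widely separated. With $w_k=\ell_k^{2/3}$, $s_k=w_k/R$ and $W_k=(n+1)Dw_k$, we require $s_1\ge n$ and $W_k\le s_{k+1}$.
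7. $L\ge8\ell_m$ is a large integer. We put $U=C_0L^{2/3}$ and require $W_m\le U/2$. Finally $N\to\infty$.

## 3 The Key Events

Fix $x$, an index $k\le m$ and a height $h\in W_k\mathbb Z$. We drop the index $k$ when no confusion can arise. Put $h_i=h+iDw$ and $b_\pm=h\pm Kw$. The *stack* above $h$ is
$$S=S_{k,h}=\sum_{i=1}^nT_{h_i}.$$
Its wells are disjoint and lie in $[h,h+W]$. Hence $0\le S\le Rw^2$ and $\|S\|_*=\sigma$. Let $Z_{k,h}$ be its coordinate.

For fixed $x$, the variables $Z_{k,h}$ are independent. Indeed, two stacks of the same scale occupy disjoint ranges of heights. If $j<k$, the terms of $S_{k,h}$ have their breakpoints in $s_k\mathbb Z\subset W_j\mathbb Z$. They are therefore affine on the range of any $S_{j,h'}$, and the derivative of each term of $S_{j,h'}$ has integral zero.

### 3.1 The local conditions

The event $\mathcal G_{x,k,h}$ depends only on the disorder in $Q$. It requires the following.

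* **(L1)** On $Q'$ we have $\theta^{h-K_0w,\,a_1}\ge h+W$ and $\theta^{h+W+K_0w,\,-a_1}\le h$.
* **(L2)** Some surface $\theta^*$ with boundary value $b_-$ satisfies $\theta^*\ge h+W$ on $Q'$ and $\operatorname{exc}_{H_Q}(\theta^*)\le\eta Rw^2$.
* **(L3)** For $b=b_\pm$ we have $\min_b(H_Q-a_cS)\ge\min_bH_Q-\eta Rw^2$.
* **(L4)** For every $i\le n$ we have $G(a_c+\delta,h_i,b_+)\ge\gamma Rw^2/2$.
* **(L5)** $|Z_{k,h'}|<R$ for all $h'\in W\mathbb Z$ with $|h'-h|\le2Kw$.

### 3.2 The conditions on the confined surface

The event $E_{x,k,h}$ requires $\mathcal G_{x,k,h}$ together with the following.

* **(F1)** $\phi_x\in[h,h+W)$, $\ |\phi_x|\le U/2$, and $|\phi-\phi_x|\le K_0w$ on $\partial Q$.
* **(F2)** $|\phi^{\ell,\pm a_1}-h|\le Kw$ on $\partial Q\cup\{x\}$.
* **(F3)** With $a_*=(a_c+1)R^2$, we have $|\phi_x^{\ell_j,\pm a_*}-\phi_x|\le W_k$ for every $j<k$.

For fixed $x$ and $k$, these events are disjoint as $h$ varies.

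**Theorem 3.1.** *For every $n$, the remaining parameters can be chosen as in §2.4 so that, for all large $N$ and every $k\le m$,*
$$\sum_h\mathbf P(E_{x,k,h})\ge\frac12 .$$

## 4 Resampling a Stack: Local Success

For $u\in\mathbb R$, the gain available in $Q$ from a defect at height $u$ is
$$\Gamma_Q(u)=H_Q(\phi)-\min\Big\{H_Q(\chi)-\sum_{y\in Q}V(\chi_y-u):\ \chi=\phi\text{ on }\partial Q\Big\}.$$
Call $Q=Q_\ell(x)$ *successful* if $\int_{-U}^U\Gamma_Q(u)\,du\ge M\ell^2$.

Fix $x\in\Lambda^*$, and let $Z'_{k,h}$ be new independent standard Gaussians. Let $B^{k,h}$ be the environment obtained from $B$ by replacing the single coordinate $Z_{k,h}$ with $Z'_{k,h}$. It has the law of $B$ and is independent of $Z_{k,h}$. Define
$$\mathcal A_{k,h}=\{Z_{k,h}\in I\}\cap\{B^{k,h}\in E_{x,k,h}\}.$$

In this section, $\widehat H$ and $\widehat\phi$ denote energies and confined surfaces in the environment $B^{k,h}$. On $\mathcal A_{k,h}$, condition (L5) gives $|Z'_{k,h}|<R$. By (2.2), up to an additive constant which we discard,
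$$H=\widehat H-\tilde aS\qquad\text{for some }\tilde a\in[a_c,a_c+\eta].\tag{4.1}$$

### 4.1 The surface stays near the stack

**Lemma 4.1.** *On $\mathcal A_{k,h}$ we have $b_-\le\phi\le b_+$ on $\partial Q\cup\{x\}$.*

*Proof.* By Lemma 2.1(b) and (F1), $\widehat\phi^{\ell,a_1}\ge\widehat\phi\ge h-K_0w$ on $\partial Q$. Since $q=0$ on $Q$, the same lemma applied in $Q$, together with (L1), gives $\widehat\phi^{\ell,a_1}\ge h+W$ on $Q'$.

Thus the terms of $S$ vanish at all heights above $\widehat\phi^{\ell,a_1}$. Apply Lemma 2.1(b) in $\Lambda_N$ with $H_1=\widehat H^q-\tilde aS$ and $H_2=\widehat H^q-\langle f,\cdot\rangle$, where $f=a_1w^{-2}\mathbf 1_Q$. It gives $\phi\le\widehat\phi^{\ell,a_1}$. Symmetrically, $\phi\ge\widehat\phi^{\ell,-a_1}$. Now use (F2). ∎

### 4.2 Every well can be reached cheaply

**Lemma 4.2.** *On $\mathcal A_{k,h}$, for each $i\le n$ there are a number $P_i\ge\gamma\ell^2/(4\delta)$ and a surface $\phi^i$ on $Q$, equal to $\phi$ on $\partial Q$, such that*
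$$H_Q(\phi^i)\le H_Q(\phi)+\delta P_i/s$$
*and $|\phi^i_y-h_i|\le s$ for at least $P_i$ sites $y\in Q$.*

*Proof.* By (L3), (4.1) and $S\le Rw^2$,
$$\min\nolimits_{b_\pm}H_Q\ge\min\nolimits_{b_\pm}\widehat H_Q-2\eta Rw^2 .$$
Since $H_Q\le\widehat H_Q$, the surface from (L2) satisfies $\operatorname{exc}_{H_Q}(\theta^*)\le3\eta Rw^2$.

Let $\chi^i$ minimize $\widehat H_Q-(a_c+\delta)T_{h_i}$ with boundary value $b_+$. Let $P_i$ be the number of $y\in Q'$ with $|\chi^i_y-h_i|\le s$, so that $T_{h_i}(\chi^i)\le P_i/s$. Since $H_Q\le\widehat H_Q-a_cT_{h_i}$, condition (L4) gives
$$\operatorname{exc}_{H_Q}(\chi^i)\le\delta P_i/s-\gamma Rw^2/2+2\eta Rw^2 .$$
Adding the two bounds, and using $Rw^2=\ell^2/s$ and $\eta\le\gamma/20$, we obtain
$$0\le\operatorname{exc}_{H_Q}(\theta^*)+\operatorname{exc}_{H_Q}(\chi^i)\le\frac{\delta P_i}{s}-\frac{\gamma\ell^2}{4s}.$$
This proves the lower bound on $P_i$.

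Put $\phi^i=(\phi\vee\theta^*)\wedge\chi^i$. By Lemma 4.1 it equals $\phi$ on $\partial Q$. Two applications of Lemma 2.1(a) give the energy bound. At the sites counted by $P_i$ we have $\chi^i\le h+W\le\theta^*$, so $\phi^i=\chi^i$ there. ∎

### 4.3 The integrated gain

**Theorem 4.3.** *If $n$ is large enough in terms of $M$ and $V$, then $Q_{\ell_k}(x)$ is successful on $\mathcal A_{k,h}$.*

*Proof.* Let $\omega_i(u)=\min\{1,(2-|u-h_i|/s)_+\}$. These weights satisfy $\sum_i\omega_i\le1$ and $\int\omega_i=3s$. They are supported in $[h,h+W]$, which lies in $[-U,U]$ by (F1).

Test the minimum defining $\Gamma_Q(u)$ with $\phi^i$, given weight $\omega_i(u)$, and with $\phi$, given the remaining weight. This yields
$$\Gamma_Q(u)\ge\sum_{i=1}^n\omega_i(u)\Big[\sum_{y\in Q}V(\phi^i_y-u)-\frac{\delta P_i}{s}\Big]-\sum_{y\in Q}|V(\phi_y-u)| .$$
Since $\omega_i$ is $1/s$-Lipschitz and $\int V=7\delta$, we have $\int\omega_i(u)V(t-u)\,du\ge7\delta\,\omega_i(t)-C_V/s$ for every $t$. Using $s\ge n$, we get
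$$\int_{-U}^U\Gamma_Q(u)\,du\ge\sum_{i=1}^n(7\delta-3\delta)P_i-C_V\ell^2\ge(n\gamma-C_V)\ell^2 .$$
It suffices to take $n\gamma\ge M+C_V$. ∎

## 5 Collecting the Gains over Scales and Locations

### 5.1 Success on some scale

The constant in the next proposition does not depend on $M$ or $n$.

**Proposition 5.1.** $\mathbf P\big(Q_{\ell_k}(x)\text{ is successful for some }k\le m\big)\ge1/48$.

*Proof.* For fixed $x$ and $k$, the events $\mathcal A_{k,h}$ are disjoint. Indeed, if $\mathcal A_{k,h}$ and $\mathcal A_{k,h'}$ both hold with $h\ne h'$, then Lemma 4.1 at the site $x$ gives $|h-h'|\le2Kw$. Condition (L5) for $B^{k,h}$ then gives $|Z_{k,h'}|<R$, contradicting $Z_{k,h'}\in I$. Writing $\mathcal A_k=\bigcup_h\mathcal A_{k,h}$, Theorem 3.1 gives
$$\mathbf P(\mathcal A_k)=p\sum_h\mathbf P(E_{x,k,h})\ge p/2 .$$

Next fix $x$ and $j<k$. Given $h'$ and $h$, let $B''$ be the environment in which both $Z_{j,h'}$ and $Z_{k,h}$ are replaced by their primed copies. On $\mathcal A_{j,h'}\cap\mathcal A_{k,h}$, the energies in $B''$ and $B^{k,h}$ differ by $\tilde aS_{j,h'}$ with $0\le\tilde a\le a_c+1$. The terms of this difference sit in $Q_{\ell_j}(x)$ and are Lipschitz with constant $(a_c+1)s_j^{-2}=a_*w_j^{-2}$.

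By Lemma 2.1(b), $\phi(B'')$ therefore lies between the two surfaces $\phi^{\ell_j,\pm a_*}(B^{k,h})$. Conditions (F1) and (F3) then give
$$\phi_x(B'')\in\mathcal I_h:=[h-W_k,\ h+2W_k).$$

The variable $Z_{j,h'}$ is independent of $(B^{j,h'},B'')$. This pair has the law of $(B,B^{k,h})$, and $Z_{k,h}$ is a coordinate of its first member. Hence
$$\mathbb P(\mathcal A_{j,h'}\cap\mathcal A_{k,h})\le p\,\mathbb P\big(B\in E_{x,j,h'},\ Z_{k,h}\in I,\ \phi_x(B^{k,h})\in\mathcal I_h\big).$$
The events $E_{x,j,h'}$ are disjoint, so the sum over $h'$ is at most $p^2\,\mathbb P(\phi_x\in\mathcal I_h)$. Summing over $h$ gives $\mathbb P(\mathcal A_j\cap\mathcal A_k)\le3p^2$.

Since $1/12\le mp\le1/6$, inclusion–exclusion yields
$$\mathbf P\Big(\bigcup_k\mathcal A_k\Big)\ge\frac{mp}2-\frac32(mp)^2\ge\frac{mp}4\ge\frac1{48}.$$
Theorem 4.3 completes the proof. ∎

### 5.2 Proofs of Theorems 1 and 2

*Proof of Theorem 1.* By Proposition 5.1, the expected number of sites of $\Lambda^*$ that are centres of successful squares is at least $N^2/240$. Go through these squares in decreasing order of size. Keep $Q_\ell(x)$ if $Q_{\ell+1}(x)$ misses the similarly enlarged squares already kept. Every centre then lies in $Q_{2\ell+2}(x)$ for some kept square $Q_\ell(x)$. So the family $\mathcal F$ of kept squares satisfies
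$$\mathbb E\sum_{Q_\ell(x)\in\mathcal F}\ell^2\ge cN^2 .$$

No edge meets two squares of $\mathcal F$, so $\phi$ can be modified in all of them at once. Writing $V_u=V(\cdot-u)$, we obtain for every $u$
$$\mathsf{GE}_N(V_u)\le H_{\Lambda_N}(\phi)-\sum_{Q\in\mathcal F}\Gamma_Q(u)+\sum_{y\in\Lambda_N}|V(\phi_y-u)| .$$
Average over $u\in[-U,U]$, and use (2.3) and $U=C_0L^{2/3}$:
$$\frac1{2U}\int_{-U}^U\mathbb E\,\mathsf{GE}_N(V_u)\,du\le\mathbb E\,\mathsf{GE}_N(0)+\frac{N^2}{2U}\big(C+\|V\|_1-cM\big).\tag{5.1}$$
The constants $C$ and $c$ are absolute. Choose $M$ so that the bracket is at most $-1$.

Finally, restrict the minimum defining $\mathsf{GE}_{N+2}(V)$ to surfaces equal to $-u$ on the outermost layer of $\Lambda_{N+2}$. Shift invariance gives
$$\mathbb E\,\mathsf{GE}_{N+2}(V)\le\mathbb E\,\mathsf{GE}_N(V_u)+C_VN(1+u^2).$$
Insert this in (5.1), divide by $N^2$ and let $N\to\infty$. The result is $e(V)\le e(0)-1/(2U)$. ∎

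*Proof of Theorem 2.* Since $H_{\Lambda_N}(\chi^N)\ge\mathsf{GE}_N(0)$, we have $\sum_yV(\chi_y^N)\ge\mathsf{GE}_N(0)-\mathsf{GE}_N(V)$. The lower limit in question is therefore at least $(e(0)-e(V))/\|V\|_\infty$. ∎

Propositions 2.2 and 2.3 and Theorem 3.1 are proved in the remaining sections.

## 6 The Confined Surface Is Regular at Most Locations

### 6.1 A bound at every wavelength

We bound the surface one band of frequencies at a time. Related scale-by-scale estimates for curves in a Brownian potential appear in [OPW].

**Lemma 6.1.** *Let $\Lambda$ be a square of side at most $N$, and let $0\le q\le\mu\le1$ on $\Lambda$. Let $A=-\Delta+q$ with zero boundary conditions, and let $\alpha$ be its least eigenvalue. Let $\phi$ minimize $H^q(\chi)=\frac12\langle\chi,A\chi\rangle+\sum B_y(\chi_y)$, extended by zero. Then for all $z\in\mathbb Z^2$,*
$$\mathbb E\|\phi\|^2\le CN^2\alpha^{-2/3},\qquad\mathbb E\|\phi(\cdot+z)-\phi\|^2\le CN^2|z|^{4/3},\tag{6.1}$$
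$$\mathbb E\min H^q\le\mathbb E\min H^0+C\mu N^2\alpha^{-2/3}.\tag{6.2}$$

*Proof.* For $j\ge0$, let $\mathcal V_j$ be the spectral subspace of $A$ for the interval $(9\cdot4^{-j-1},9\cdot4^{-j}]$. Write $\chi^{(j)}$ for the projection of $\chi$ onto it. Put $d_j=N^24^{-j}$ and $\rho_j=N2^{2j/3}$. Comparison with the explicit spectrum of $-\Delta$ gives $\dim\mathcal V_j\le Cd_j$. In particular $d_j\ge c$ whenever $\mathcal V_j\ne0$. We claim that
$$\kappa=\max_j\|\phi^{(j)}\|/\rho_j\quad\text{satisfies}\quad\mathbb E\kappa^2\le C .$$

Fix $t\ge1$ and $j$ with $\mathcal V_j\neq0$. Consider the event that $\|\phi^{(j)}\|\ge t\rho_j$ and $\kappa\le2t$. We use two nets.

* Let $\mathcal N$ be a $(t\rho_j/16)$-net of $\{\psi\in\mathcal V_j:t\rho_j\le\|\psi\|\le2t\rho_j\}$, of size at most $e^{Cd_j}$.
* For each $i>j$, take a $(2^{j-i}t\rho_j)$-net of the ball of radius $2t\rho_i$ in $\mathcal V_i$, of size at most $e^{C(i-j)d_i}$. Let $\mathcal N'$ consist of the sums of one point from each of these nets. Then $|\mathcal N'|\le e^{Cd_j}$.

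On the event considered, there are $\psi\in\mathcal N$ and $\zeta\in\mathcal N'$ such that $\phi$ belongs to
$$\mathcal K=\{\chi:\ \|\chi^{(j)}-\psi\|\le t\rho_j/16,\ \ \|\chi-\zeta\|\le Ct\rho_j\}.$$
For $\chi\in\mathcal K$,
$$\tfrac12\langle\chi,A\chi\rangle-\tfrac12\langle\chi-\psi,A(\chi-\psi)\rangle=\tfrac12\langle\psi,A\psi\rangle+\langle\chi^{(j)}-\psi,A\psi\rangle\ge9\cdot4^{-j}\big(\tfrac18-\tfrac1{16}\big)\|\psi\|^2 .$$
By shift invariance, $\mathbb E\min_{\mathcal K}H^q\ge\mathbb E\min_{\mathcal K-\psi}H^q+c4^{-j}t^2\rho_j^2$.

On the other hand, $\phi\in\mathcal K$ implies $\min_{\mathcal K}H^q\le\min_{\mathcal K-\psi}H^q$. On both sets, $\|\chi-\zeta\|_1\le CtN\rho_j$. The Borell–TIS inequality therefore gives
$$\mathbb P(\phi\in\mathcal K)\le2\exp\Big(-c\,\frac{16^{-j}t^4\rho_j^4}{tN\rho_j}\Big)=2e^{-ct^3d_j}.$$
For large $t$, summing over the nets and over $j$ gives $\mathbb P(t<\kappa\le2t)\le Ce^{-ct^3}$. This proves the claim.

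Only indices with $4^j\le9/\alpha$ occur, which gives the first bound in (6.1). The second follows by summing
$$\|\phi^{(j)}(\cdot+z)-\phi^{(j)}\|\le C\min(1,|z|2^{-j})\,\kappa\rho_j .$$

For (6.2), note that $-\Delta+tq\ge t\alpha$ for $0<t\le1$. The concave function $t\mapsto\min H^{tq}$ has derivative at most $\frac\mu2$ times the squared norm of the minimizer. By (6.1), the mean of this derivative is at most $C\mu N^2(t\alpha)^{-2/3}$. Now integrate over $t$. ∎

For $q\equiv1$, minimizing site by site gives $\mathbb E\min H^q\ge-CN^2$. By (6.2), $e(0)$ is finite, and hence so is $e(V)$.

*Proof of Proposition 2.2.* For the strips of §2.2, the one-dimensional Poincaré inequality on horizontal runs of $2L$ sites gives $\alpha\ge cL^{-2}$. Lemma 6.1 then gives (2.3) and the first two bounds in (2.4).

For the last bound, chain dyadically along each side of $\partial Q$. The largest of the $2\ell/r$ increments over consecutive steps of length $r$ has mean at most $C(\ell/r)^{1/2}r^{2/3}$. The sum over dyadic $r\le2\ell$ is at most $C\ell^{2/3}$. ∎

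### 6.2 Unlikely local events are rarely met

The following is a standard Peierls-type estimate. Estimates of this kind for maximal paths are used in [BSS].

**Lemma 6.2.** *Let $r\ge1$ be an integer, $t\ge r^{2/3}$ and $0<\varepsilon\le1/2$. For $y\in\mathbb Z^2$ and $h\in t\mathbb Z$, let $\mathcal D_{y,h}$ be an event of probability at most $\varepsilon$, determined by the disorder in $Q_r(y)$. Then*
$$\mathbf P\big(\mathcal D_{x,\,t\lfloor\phi_x/t\rfloor}\big)\le C/\log(1/\varepsilon).$$

*Proof.* Split $\Lambda_N$ into maximal progressions $y_1,\dots,y_k$ with step $(2r+1,0)$. The preceding point $y_0$ lies outside $\Lambda_N$, so $\phi_{y_0}=0$. The squares $Q_r(y_i)$ are disjoint. Hence, with $u_0=0$,
$$\mathbb E\sum_{u_1,\dots,u_k\in t\mathbb Z}\exp\Big(\sum_{i=1}^k\Big[\log(1/\varepsilon)\mathbf 1_{\mathcal D_{y_i,u_i}}-\frac{|u_i-u_{i-1}|}{t}\Big]\Big)\le C^k .$$
Keep only the term with $u_i=t\lfloor\phi_{y_i}/t\rfloor$ and apply Jensen's inequality:
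$$\log(1/\varepsilon)\sum_i\mathbb P(\mathcal D_{y_i,u_i})\le Ck+t^{-1}\sum_i\mathbb E|\phi_{y_i}-\phi_{y_{i-1}}| .$$
By (6.1), the sum of the right side over all progressions is at most $CN^2$. ∎

### 6.3 A local force rarely causes a long jump

The mean displacement caused by a local force grows like $w\log(L/\ell)$. We need a bound without the logarithm. The proof varies a single Gaussian coordinate, as in Wegner's estimate [We].

**Lemma 6.3.** *For all $a,\varepsilon>0$ there is $K'=K'(a,\varepsilon)$ such that, for every scale $\ell\le L/8$,*
$$\mathbf P\Big(\max_\pm\max_{\partial Q\cup\{x\}}|\phi^{\ell,\pm a}-\phi_x|>K'w\Big)\le\varepsilon .$$

*Proof.* By symmetry it suffices to treat $\phi^+=\phi^{\ell,a}$. Let $f=aw^{-2}\mathbf 1_Q$ and $\beta=\|f\|_1\le9aw$. Let $\psi=A^{-1}f\ge0$, extended by zero. For each $x$, the surface $\phi^+-\psi$ has the law of $\phi$.

*Step 1: the mean displacement.* On $\mathbb Z^2$ we have $\Delta\psi=\nu-f$, where $\nu\ge0$ has total mass $\beta$ and vanishes on $Q_{L/4}(x)$. Thus $\psi$ is the convolution of $\nu-f$ with the lattice potential kernel, whose gradient at $z$ is $O(1/(1+|z|))$ [LL, §4.4]. It follows that $|\nabla\psi(y)|\le C\beta/(\ell+|y-x|)$ on $Q_{L/6}(x)$. Hence
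$$|\psi_y-\psi_x|\le C\beta\log(2r/\ell)\le C_ar^{2/3}\qquad(y\in Q_{r+1}(x),\ \ell\le r\le L/8).\tag{6.3}$$

Also $\psi_x\le C\beta\log(L/\ell)$. Otherwise (6.3) would give $\psi_x/2\le\psi\le2\psi_x$ on $Q_{L/8}(x)$. Since $A\ge cL^{-2}$, this would imply $c\psi_x^2\le\langle\psi,A\psi\rangle=\langle f,\psi\rangle\le2\beta\psi_x$, a contradiction for large $C$.

By (2.4) and (6.3), $\mathbf E\max_{\partial Q}|\phi^+-\phi^+_x|\le C_aw$. It therefore suffices to control $X=\phi^+_x-\phi_x$. By Lemma 2.1(b), $X\ge0$, and its mean for fixed $x$ is $\psi_x$. We shall prove that
$$\mathbf P(2^jw<X\le2^{j+1}w)\le C_a2^{-j/3}\qquad(j\ge20),\tag{6.4}$$
which implies the lemma. If $2^j\ell>L/8$, Markov's inequality gives the better bound $C_aj2^{-j}$. From now on assume $r=2^j\ell\le L/8$, and put $J=2^jw$.

*Step 2: a jump is a near tie.* For $h\in\frac J{100}\mathbb Z$, let
$$\tau_h(\chi)=\frac1{|Q_r(x)|}\sum_{y\in Q_r(x)}\Big(1-\frac{|\chi_y-h|}J\Big)_+,\qquad Y=\min H^q-\min(H^q-\langle f,\cdot\rangle).$$
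Define
$$\mathcal B_h=\{\tau_h(\phi)\ge3/4,\ \ \tau_h(\phi^+)\le1/4,\ \ |Y-\beta h|\le3\beta J\}.$$

By (2.4) and (6.3), outside an event of $\mathbf P$-probability $C_ar^{2/3}/J=C_a2^{-j/3}$, the averages of $|\phi-\phi_x|$ and $|\phi^+-\phi_x^+|$ over both $Q$ and $Q_r(x)$ are at most $J/100$. Note also that $\langle f,\phi\rangle\le Y\le\langle f,\phi^+\rangle$. So outside that event, $J<X\le2J$ implies $\mathcal B_{h^*}$, where $h^*=\frac J{100}\lfloor100\phi_x/J\rfloor$.

Let $Z_h$ be the coordinate of $\tau_h$, and put $z_*=2^{j/6}$. Since $J/100\ge r^{2/3}$, Lemma 6.2 gives $\mathbf P(Z_{h^*}>z_*)\le C2^{-j/3}$.

*Step 3: near ties are unlikely.* Fix $x$ and $h$. Condition on the part $B^\perp$ of the disorder independent of $Z_h$, and regard everything as a function of $z=Z_h$. We have $1/\|\tau_h\|_*\ge r\sqrt J=2^{3j/2}w^2$.

Suppose $\mathcal B_h$ holds at two values $z<z'$. Test the first minimum in $Y(z')$ with $\phi(z)$, and the second minimum in $Y(z)$ with $\phi^+(z')$. By (2.2),
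$$Y(z')-Y(z)\le-\big(\tfrac34-\tfrac14\big)(z'-z)/\|\tau_h\|_* .$$
The left side is at least $-6\beta J$, so $z'-z\le C_a2^{-j/2}$.

Thus the values of $z$ for which $\mathcal B_h$ holds, if any, lie in an interval $[z_0,z_0+C_a2^{-j/2}]$, where $z_0$ is their infimum. Comparing minimizers in the same way shows that $\tau_h(\phi(z))$ is nondecreasing in $z$. It is therefore at least $3/4$ for all $z>z_0$. If $z_0\le z_*$, the Gaussian density on $[z_0,\infty)$ is at most $2z_*\mathbb P(Z_h>z_0)$. Consequently
$$\mathbb P(\mathcal B_h,\ Z_h\le z_*)\le C_az_*2^{-j/2}\,\mathbb P(\tau_h(\phi)\ge3/4).$$
Since $\sum_h\tau_h\le101$, the sum over $h$ is at most $C_a2^{-j/3}$. This proves (6.4). ∎

## 7 Critical Wells

*Proof of Proposition 2.3.* By shift invariance we may take $t=0$.

*The limit function.* Let $g_{\ell,R}(a)=\mathbb EG(a,0,0)/(Rw^2)$. This function is nondecreasing and $1$-Lipschitz, and it vanishes at $0$.

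Apply Lemma 6.1 in $Q$ with $q\equiv\mu=C_1s^{-3}$, where $C_1$ is a large absolute constant and $s^3\ge C_1$. The minimizer $\chi$ satisfies $\mathbb E\|\chi\|^2\le\ell^2s^2/4$, so $\mathbb ET_0(\chi)\ge Rw^2/2$. By (6.2), its expected $H_Q$-excess is at most $C\ell^2/s=CRw^2$. Hence
$$g_{\ell,R}(a)\ge a/2-C .$$

By a diagonal argument, choose $\mathcal L$ along which $g_{\ell,R}$ converges locally uniformly to a function $g_R$, for every $R$. Then choose $\mathcal R$ along which $g_R$ converges locally uniformly to a function $g$. This function is continuous and nondecreasing, vanishes at $0$, and tends to infinity. Let $a_c$ be its largest zero.

*Changing the boundary value.* Take $\psi$ equal to $0$ on $Q'$ and $1$ on $\partial Q$, with $\|\nabla\psi\|^2\le C$. Shift invariance gives
$$\mathbb E\min\nolimits_b(H_Q-aT_0)=\tfrac{b^2}2\|\nabla\psi\|^2+\mathbb E\min\nolimits_0\big(H_Q-aT_0+b\langle\nabla\psi,\nabla\cdot\rangle\big).$$
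The last term is concave in $b$, and $\mathbb E\min_bH_Q$ does not depend on $b$. So, with $\Phi(b)=\mathbb EG(a,0,b)$, the function $\Phi(b)+Cb^2$ is convex.

Since $0\le\Phi\le aRw^2$, every one-sided derivative of $\Phi$ has absolute value at most $aRw^2/v+Cv$, for every $v>0$. Taking $v=\sqrt R\,w$ gives
$$|\Phi(b)-\Phi(0)|\le C_aK\sqrt R\,w^2\qquad(|b|\le Kw).\tag{7.1}$$

*Concentration.* Let $|b|\le Kw$, and let $\chi$ minimize $H_Q-aT_0$ with boundary value $b$. Take $v\ge\max(K,2)$. By Theorem 1.1, with probability at least $1-Ce^{-cv^3}$, the surfaces $\theta^{\pm vw}$ stay within $vw/2$ of their boundary values. They then lie respectively above and below the well, and Lemma 2.1(b) places both $\chi$ and $\theta^b$ between them. So $\mathbb E\max|\chi-\theta^b|\le C_Kw$, and the Poincaré inequality gives
$$\operatorname{Var}G(a,0,b)\le C_K\ell^2w=C_Kw^4.\tag{7.2}$$
The proposition follows from (7.1), (7.2) and Chebyshev's inequality. ∎

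## 8 Probability Bounds for the Key Events

We first show that a stack lowers the energy by no more than its wells do separately. For $1\le i<n$, put $c_i=h_i+Dw/2$.

**Lemma 8.1.** *Suppose that $\max|\theta^{c_i}-c_i|\le Dw/4$ for $1\le i<n$. Put $c_0=b_-$ and $c_n=b_+$. Then for $a\ge0$,*
$$\min\nolimits_{b_-}(H_Q-aS)\ge\min\nolimits_{b_-}H_Q-\sum_{i=1}^nG(a,h_i,c_{i-1}),$$
$$\min\nolimits_{b_+}(H_Q-aS)\ge\min\nolimits_{b_+}H_Q-\sum_{i=1}^nG(a,h_i,c_i).$$

*Proof.* Let $S_i=T_{h_1}+\dots+T_{h_i}$. Let $\chi$ have boundary value $b_-$, let $i\ge2$, and put $\theta=\theta^{c_{i-1}}$. The surface $\theta$ passes between wells $i-1$ and $i$, so
$$S_i(\chi)=S_{i-1}(\chi\wedge\theta)+T_{h_i}(\chi\vee\theta).$$
By (2.1),
$$(H_Q-aS_i)(\chi)\ge(H_Q-aS_{i-1})(\chi\wedge\theta)+\big[(H_Q-aT_{h_i})(\chi\vee\theta)-H_Q(\theta)\big].$$
The bracket is at least $-G(a,h_i,c_{i-1})$, and $\chi\wedge\theta$ has boundary value $b_-$. Induction on $i$ gives the first inequality. The second is symmetric. ∎

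*Proof of Theorem 3.1.* By Lemma 6.2 with $r=\ell$ and $t=W$, there is an absolute $\varepsilon_0>0$ with the following property. If $\mathbb P(\mathcal G_{x,k,h}^c)\le\varepsilon_0$ for all deterministic $x$ and $h$, then the local conditions hold at $h=W\lfloor\phi_x/W\rfloor$ with $\mathbf P$-probability at least $7/8$. We now choose the parameters in order.

1. By (2.4), choose absolute $K_0$ and $C_0$ so that (F1) holds at $h=W\lfloor\phi_x/W\rfloor$ with $\mathbf P$-probability at least $7/8$.

2. By Theorem 1.1, choose $D$ so that the hypothesis of Lemma 8.1 fails with probability at most $\varepsilon_0/10$.

3. The surface $\theta^{b,a}$ has the law of $b+\theta^0+aw^{-2}(-\Delta_Q)^{-1}\mathbf 1$. For $a>0$, the last term is at most $Caw$ on $Q$ and at least $caw$ on $Q'$. By Theorem 1.1, choose $a_1$ so that (L1) fails with probability at most $\varepsilon_0/10$.

4. Put $K=K'(a_1,1/8)+(n+1)D$, with $K'$ from Lemma 6.3. Then (F2) holds at $h=W\lfloor\phi_x/W\rfloor$ with $\mathbf P$-probability at least $7/8$.

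5. As in step 3, choose $a_2$ so that $\theta^*=\theta^{b_-,a_2}$ is at least $h+W$ on $Q'$, except with probability $\varepsilon_0/10$. With $f=a_2w^{-2}\mathbf 1_Q$, its excess is at most $\langle f,\theta^*-\theta^{b_-}\rangle$, which has mean at most $Ca_2^2w^2$. For large $R$, Markov's inequality shows that (L2) fails with probability at most $\varepsilon_0/5$.

6. None of $D$, $a_1$, $K$ and $a_2$ depends on $R$ or $\ell$. Recall that $g(a_c)=0$ and $g(a_c+\delta)=\gamma$. Apply Proposition 2.3 with $2K$ in place of $K$. For large $R\in\mathcal R$, and then all large $\ell\in\mathcal L$, it shows that except with probability $\varepsilon_0/10$, condition (L4) holds and each term $G$ in Lemma 8.1, with $a=a_c$, is at most $\eta Rw^2/n$. Together with step 2, the latter gives (L3). Condition (L5) involves at most $4K+1$ standard Gaussians, so for large $R$ it fails with probability at most $\varepsilon_0/10$. Thus $\mathbb P(\mathcal G_{x,k,h}^c)\le\varepsilon_0$.

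7. Now $R$, $a_*$ and $m$ are fixed. Separate the scales so widely that $K'(a_*,1/(8m))\,w_j\le W_k$ whenever $j<k$. By Lemma 6.3, (F3) holds with $\mathbf P$-probability at least $7/8$.

These estimates hold for every $L\ge8\ell_m$ and all large $N$. Each of the four groups of conditions fails with $\mathbf P$-probability at most $1/8$, which proves the theorem. ∎

**Remark.** The number $\gamma$ comes from a compactness argument, so the proof gives no rate as the defect weakens. By analogy with the prediction of [HN] for polymers, one expects $e(0)-e(\lambda V)$ to be exponentially small in $1/\lambda$. We do not prove this, nor do we treat positive temperature.

## References

[BK] L. Balents and M. Kardar. Delocalization of flux lines from extended defects by bulk randomness. *Europhys. Lett.* 23 (1993).

[BSS] R. Basu, V. Sidoravicius and A. Sly. Last passage percolation with a defect line and the solution of the slow bond problem. arXiv:1408.3464.

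[vdBK] J. van den Berg and H. Kesten. Inequalities for the time constant in first-passage percolation. *Ann. Appl. Probab.* 3 (1993).

[Bo] V. I. Bogachev. *Gaussian Measures.* Amer. Math. Soc., 1998.

[BV] E. Bolthausen and Y. Velenik. Critical behavior of the massless free field at the depinning transition. *Comm. Math. Phys.* 223 (2001).

[DEHP] B. Dembin, D. Elboim, D. Hadas and R. Peled. Minimal surfaces in random environment. arXiv:2401.06768.

[DEP] B. Dembin, D. Elboim and R. Peled. Minimal surfaces in strongly correlated random environments. arXiv:2504.10379.

[GM] G. Grinstein and S.-K. Ma. Roughening and lower critical dimension in the random-field Ising model. *Phys. Rev. Lett.* 49 (1982).

[HN] T. Hwa and T. Nattermann. Disorder-induced depinning transition. *Phys. Rev. B* 51 (1995).

[Ka] M. Kardar. Depinning by quenched randomness. *Phys. Rev. Lett.* 55 (1985).

[KP] J. Kim and D. Pollard. Cube root asymptotics. *Ann. Statist.* 18 (1990).

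[KO] C. Külske and E. Orlandi. Continuous interfaces with disorder: even strong pinning is too weak in two dimensions. *Stochastic Process. Appl.* 118 (2008).

[LL] G. F. Lawler and V. Limic. *Random Walk: A Modern Introduction.* Cambridge Univ. Press, 2010.

[LF] R. Lipowsky and M. E. Fisher. Wetting in random systems. *Phys. Rev. Lett.* 56 (1986).

[OPW] F. Otto, M. Palmieri and C. Wagner. On minimizing curves in a Brownian potential. Preprint, 2025.

[TL] L.-H. Tang and I. F. Lyuksyutov. Directed polymer localization in a disordered medium. *Phys. Rev. Lett.* 71 (1993).

[Vi] J. Villain. Commensurate-incommensurate transition with frozen impurities. *J. Physique Lett.* 43 (1982).

[We] F. Wegner. Bounds on the density of states in disordered systems. *Z. Phys. B* 44 (1981).
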